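\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\title{Dimension versus distortion in Assouad's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $n\ge1$ be an integer and let $(X,d)$ be a metric space of Assouad dimension less than $n+1$. We prove that, as $\e\to0$, the snowflake $(X,d^{1-\e})$ embeds into $\R^{2n+1}$ with distortion $\e^{-O(1)}$, and into $\R^{3n+2}$ with distortion $\e^{-1/2}(\log(1/\e))^{O(1)}$. The dimension $2n+1$ and the exponent $1/2$ are both optimal, but they cannot be attained together: for some such $X$, the distortion in $\R^{2n+1}$ is at least of order $1/\e$. If the Assouad dimension is less than $3/2$, then the exponent $1/2$ is attained in $\R^4$, and this dimension is sharp.
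\end{abstract}
\maketitle

\section{Introduction}

Metric spaces below are separable, $B(x,r)$ denotes a closed ball, and $\R^N$ carries the Euclidean norm $|\cdot|$. For a normed space $Y$, let $c_Y(X,d)$ be the infimum of those $D$ for which some $F:X\to Y$ satisfies $d(x,y)\le\|F(x)-F(y)\|\le Dd(x,y)$ for all $x,y\in X$. If $Y=\R^N$, then by compactness~\cite[Lem.~4.9]{Ass83},
\begin{equation}\label{eq:finite}
c_Y(X,d)=\sup\{c_Y(Z,d):\ Z\subseteq X\text{ finite}\}.
\end{equation}

Call $X$ \emph{$(C_0,s)$-homogeneous} if, whenever $0<r\le R$, each subset of diameter at most $R$ is a union of at most $C_0(R/r)^s$ sets of diameter at most $r$. The \emph{Assouad dimension} $\dim_AX$ is the infimum of those $s$ for which this holds with some $C_0$. It is finite exactly when $X$ is doubling, and a space with doubling constant $K$ is $(K^{O(1)},\log_2K)$-homogeneous.

Assouad~\cite{Ass83} proved that the snowflake $(X,d^{1-\e})$ of a doubling space admits a bi-Lipschitz embedding into some $\R^N$. Naor and Neiman~\cite{NN12} removed the dependence of $N$ on $\e$.

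\begin{theorem}[Naor--Neiman]\label{thm:NN}
If $X$ has doubling constant $K$, $\e\in(0,1/2)$ and $\delta\in(0,1]$, then $c_{\R^N}(X,d^{1-\e})\lesssim(\e^{-1}\log K)^{1+\delta}$ for some $N\lesssim\delta^{-1}\log K$.
\end{theorem}

Two obstructions limit any improvement of this theorem. Distortion of order $\e^{-1/2}$ can be necessary even in Hilbert space~\cite{LMN05,NN12}. Also, some $n$-dimensional simplicial complexes have no topological embedding into $\R^{2n}$, so the class of spaces with $\dim_AX<n+1$ requires $N\ge2n+1$. Our main result reaches each of these limits, the first up to logarithmic factors.

\begin{theorem}\label{thm:main}
Let $n\ge1$ be an integer and suppose that $\dim_AX<n+1$. There is $C>0$ such that the following hold for all sufficiently small $\e>0$.
\begin{enumerate}
\item[(i)] $c_{\R^{2n+1}}(X,d^{1-\e})\le\e^{-C}$.
\item[(ii)] $c_{\R^{3n+2}}(X,d^{1-\e})\le\e^{-1/2}(\log(1/\e))^C$.
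\item[(iii)] If $\dim_AX<3/2$, then $c_{\R^4}(X,d^{1-\e})\le\e^{-1/2}(\log(1/\e))^C$.
\end{enumerate}
If $X$ is $(C_0,s)$-homogeneous with $s<n+1$, or with $s<3/2$ in part (iii), then $C$ and the threshold for $\e$ depend only on $C_0,s,n$.
\end{theorem}

In particular, for doubling constant $K$ the distortion is $\e^{-1/2-o(1)}$ in dimension $3\lfloor\log_2K\rfloor+2$. One would like to have the dimension of (i) together with the distortion of (ii). This is impossible.

\begin{theorem}\label{thm:lower}
For every integer $n\ge1$ and every $\sigma>n$ there are $c>0$ and a compact metric space $X$ with $\dim_AX\le\sigma$ that has no topological embedding into $\R^{2n}$ and satisfies, for all $\e\in(0,1/2)$,
$$
c_{\R^{2n+1}}(X,d^{1-\e})\ge\frac c\e\qquad\text{and}\qquad c_{\ell_2}(X,d^{1-\e})\ge\frac c{\sqrt\e}.
$$
\end{theorem}

\subsection{The least dimension that allows the optimal exponent}
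For the class of spaces with $\dim_AX<3/2$, the two theorems locate both transitions exactly. In $\R^2$ there may be no embedding. In $\R^3$ the worst distortion is polynomial in $1/\e$, with exponent at least $1$. In $\R^4$, and in every higher dimension, the exponent is $1/2$.

In general, let $N_*(n)$ be the least $N$ such that $c_{\R^N}(X,d^{1-\e})\le\e^{-1/2-o(1)}$ whenever $\dim_AX<n+1$. We obtain
$$
2n+2\le N_*(n)\le3n+2.
$$
We have not closed this gap, and we do not remove the logarithmic factors in these dimensions.

\begin{question}
Is $N_*(n)=2n+2$? What is the optimal exponent of $1/\e$ in $\R^{2n+1}$?
\end{question}

\subsection{Previous work and an overview of the proofs}
David and Snipes~\cite{DS13} gave a deterministic proof that $N$ need not depend on $\e$. Distortion $O(\e^{-1/2})$ in bounded dimension was achieved by Tao~\cite{Tao21} for the Heisenberg group and by Ryoo~\cite{Ryo20} for Carnot groups. For $K$-doubling subsets of Hilbert space, Ryoo~\cite{Ryo26} recently obtained distortion $O_K(\e^{-1/2-\delta})$ in dimension $K^7+O(\delta^{-1}\log K)$. Such subsets need not embed into any $\R^N$ before snowflaking~\cite{Ope26}. For general doubling spaces, distortion $O_K(\e^{-1/2})$ in dimension $O(\log K)$ is asked for in~\cite{Ryo20} and, with a precise dependence on $K$, in~\cite[Conjecture~14]{NR26}. Theorem~\ref{thm:main} concerns a finer matter, namely the actual value of the dimension. Theorem~\ref{thm:lower} shows that the exponent of the distortion depends on this value.

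As in~\cite{ABN08,NN12}, we add random perturbations one scale at a time and use the Lov\'asz Local Lemma. As in~\cite{Tao21,Ryo20,Ryo26}, each perturbation is almost orthogonal to the derivative of the map built so far, so that squares of Lipschitz constants add. A map on a general doubling space has no tangent planes, so we create them. We modify the map, at a negligible cost in its Lipschitz constant, until its increments on small balls almost lie in an $n$-dimensional subspace. This is a quantitative relative of the perturbation theorems of Bate~\cite{Bat20}. Our tool is a convex potential coming from a discrete transport problem. For part (iii) we use instead the covering of planar sets by Lipschitz graphs from Alberti, Cs\"ornyei and Preiss~\cite{ACP05}. To separate points using only $2n+1$ directions, we first reduce overlaps and then remove them, following the strategy of Gromov and Guth~\cite{GG12} for thick embeddings of complexes.

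The proof of Theorem~\ref{thm:lower} combines the ``most stretched edge'' argument for diamond-like spaces~\cite{Laa02,LP01} with the van Kampen--Flores theorem. It is in Section~\ref{sec:lower} and can be read independently.

\section{Preliminaries}

Fix $s\in(n,n+1)$ and $C_0$ such that $X$ is $(C_0,s)$-homogeneous. For part (iii) take $n=1$ and $s<3/2$. Let $N$ be the target dimension. Until the end of Section~\ref{sec:random}, the letters $C,c$ denote positive constants that depend only on $C_0$ and $s$ and may change from line to line, and ``bounded'' means at most $C$. By~\eqref{eq:finite} we may assume that $X$ is finite.

An \emph{$r$-net} is a maximal set whose distinct points are at distance greater than $r$. There is a bounded $h$ such that every $r$-net can be colored with $h$ colors, points of equal color being at distance greater than $10r$. When a pair $x,y\in X$ is understood, we write $d=d(x,y)$ and $\Delta F=F(x)-F(y)$. The orthogonal projection onto $W$ is $P_W$.

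A map $T$ of a Hilbert space is \emph{firmly nonexpansive} if $|Ta-Tb|^2\le\langle Ta-Tb,a-b\rangle$ for all $a,b$. Equivalently,
$$
|Ta-Tb|^2+|(a-b)-(Ta-Tb)|^2\le|a-b|^2.
$$
This property is preserved by averaging. If $\psi:\R^\nu\to\R$ is convex and Lipschitz, then $(\id+\partial\psi)^{-1}$ is firmly nonexpansive and moves each point by at most $\Lip(\psi)$; see~\cite[\S31]{Roc70}.

\begin{lemma}\label{lem:collapse}
Let $y_1,\dots,y_P\in\R^\nu$, $\rho>0$ and $\kappa\in(0,1)$. There are subspaces $V_1,\dots,V_P$ of dimension at most $n$ and a firmly nonexpansive $T:\R^\nu\to\R^\nu$ such that
$$
\|T-\id\|_\infty\le C\nu^C\kappa^{-1}\rho P^{\frac1{n+1}},\qquad |y-y_i|\le\rho\implies\dist(Ty-Ty_i,V_i)\le\kappa\rho.
$$
\end{lemma}

\begin{proof}
We may assume that $\nu>n$. Put $b=\binom\nu{n+1}$, and let $\ell>0$ be chosen later. For each $I\subseteq\{1,\dots,\nu\}$ of size $n+1$, take a set $G_I$ of $2P$ points of $\ell\mathbb Z^I\subseteq\R^\nu$ of norm at most $C\ell P^{1/(n+1)}$. Consider all families of probability measures $\pi_{iI}$ on $G_I$ such that $\sum_i\pi_{iI}(p)=1/2$ for every $I$ and $p\in G_I$. Let $m_{iI}$ be the barycenter of $\pi_{iI}$, and put $x_i=y_i-\sum_Im_{iI}$. Choose a family minimizing $\sum_i|x_i|^2$.

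Fix $I$, and suppose that $\pi_{i_aI}(p_a)>0$ for $a\in\mathbb Z/l\mathbb Z$. Moving the same small mass from $p_a$ to $p_{a+1}$ in each $\pi_{i_aI}$ respects the constraints. Hence $\sum_a\langle x_{i_a},p_{a+1}-p_a\rangle\le0$, which is cyclic monotonicity. Rockafellar's construction~\cite[Thm.~24.8]{Roc70} gives a convex function $\psi_I$, a supremum of affine functions with slopes in $G_I$, such that $\partial\psi_I(x_i)$ contains the support of $\pi_{iI}$ for every $i$. Put $\psi=\sum_I\psi_I$ and $T=(\id+\partial\psi)^{-1}$. Then $\|T-\id\|_\infty\le Cb\ell P^{1/(n+1)}$, and $T=x_i$ on the set $x_i+\partial\psi(x_i)$, which contains $y_i$.

Fix $i$. The atoms of $\pi_{iI}$ have mass at most $1/2$, so $\int|p-m_{iI}|\,d\pi_{iI}\ge\ell/4$. Taking $f(p)$ to be the sign of a suitable coordinate of $p-m_{iI}$, we get a vector
$$
v_I=\int f(p)(p-m_{iI})\,d\pi_{iI}\in\R^I\qquad\text{with}\qquad|v_I|\ge c\ell.
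$$
The points $m_{iI}\pm v_I/2$ are the barycenters of the probability measures $\big(1\pm\frac12(f-\int f\,d\pi_{iI})\big)\pi_{iI}$, so they lie in $\partial\psi_I(x_i)$. Thus $T(y_i\pm v_I/2)=x_i$. If $|y-y_i|\le\rho$ and $u=Ty-x_i$, then $|u|\le\rho$ and $0\le\langle u,y-y_i\mp v_I/2\rangle$. Therefore $|\langle u,v_I\rangle|\le2\rho^2$, and the quadratic form $\Phi(u)=\sum_I\langle u,v_I\rangle^2/|v_I|^2$ is at most $Cb\rho^4/\ell^2$ at this $u$.

Let $W$ be any subspace of dimension $n+1$. By the Cauchy--Binet formula, some coordinate projection $W\to\R^I$ has determinant at least $b^{-1/2}$ in absolute value, and hence all of its singular values are at least $b^{-1/2}$. So $W$ contains a unit vector at which $\Phi\ge1/b$. It follows that at most $n$ eigenvalues of $\Phi$ are less than $1/b$. Let $V_i$ be the span of their eigenvectors. Then $\dist(u,V_i)\le\sqrt{b\Phi(u)}\le Cb\rho^2/\ell$. Take $\ell=Cb\rho/\kappa$.
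\end{proof}

Call a subset of a normed space \emph{small} if for every $\rho\in(0,1)$ it is covered by $C\rho^{-s}$ balls of radius $\rho$.

\begin{lemma}\label{lem:rank}
Equip $\R^N$ with the Euclidean norm or, if $n=1$, with the $\ell_\infty$ norm. Let $Y\subseteq\R^N$ be small and $\eta\in(0,1/2)$. There is a smooth $1$-Lipschitz map $T:\R^N\to\R^N$ moving each point by at most $\eta$, such that $DT$ is $\eta^{-C}$-Lipschitz and $DT(y)$ is within $\eta$ of an operator of rank at most $n$ for each $y\in Y$. In the Euclidean case $T$ is firmly nonexpansive.
\end{lemma}

\begin{proof}
Cover $Y$ by $P\le C\rho^{-s}$ balls of radius $\rho$, where $\rho$ is a sufficiently high power of $\eta$.

In the Euclidean case, apply Lemma~\ref{lem:collapse} with radius $2\rho$ and $\kappa=c\eta$, and convolve the resulting map with a standard even mollifier of radius $\rho$. On the $i$th ball we get $\|P_{V_i^\perp}DT\|\le C\kappa$. Moreover $\Lip(DT)\le C/\rho$, and points move by at most $C\eta^{-1}\rho^{1-s/(n+1)}\le\eta$.

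Consider the $\ell_\infty$ case. For $i<j$, project the $P$ centers to the $(y_i,y_j)$-plane, and order them by $(a,b)\preceq(a',b')$ if $|b'-b|\le a'-a$. Remove chains with more than $\sqrt P$ elements for as long as possible. What remains is a union of at most $\sqrt P$ antichains. The projected centers are thus covered by at most $\sqrt P$ graphs $y_j=\gamma(y_i)$ and at most $\sqrt P$ graphs $y_i=\gamma(y_j)$ of $1$-Lipschitz functions. For $i\ne j$ let $\phi_{ij}$ be the mollification, at radius $\rho$, of
$$
\frac1{2N\sqrt P}\sum_\gamma\big[y_i-\gamma(y_j)\big].
$$
Here $[\cdot]$ is truncation to $[-5\rho,5\rho]$, and the sum is over the graphs of the form $y_i=\gamma(y_j)$. Writing $a_{ij}=\partial_i\phi_{ij}$, we have $|\partial_j\phi_{ij}|\le a_{ij}\le1/(2N)$ everywhere, and $\max\{a_{ij},a_{ji}\}\ge c/\sqrt P$ on our balls.

Define $S(y)_i=y_i-\sum_{j\ne i}\phi_{ij}(y)$ and write $DS=(b_{ij})$. Then $b_{ii}\ge1/2$, and $\sum_k|b_{ik}|\le1-a_{ij}+|b_{ij}|\le1$ for each $j\ne i$. So $S$ is $1$-Lipschitz. The absolute sum of the row $(i,j)$ of $\bigwedge^2DS$ is at most
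$$
\sum_{k\ne l}|b_{ik}||b_{jl}|\le(1-a_{ij}+|b_{ij}|)-|b_{ij}|b_{jj}\le1-\frac{a_{ij}}2,
$$
and by symmetry it is also at most $1-a_{ji}/2$. Thus $\bigwedge^2DS$ has $\ell_\infty$ operator norm at most $1-c/\sqrt P$ on our balls. Also $\|S-\id\|_\infty\le C\rho$ and $\Lip(DS)\le C/\rho$.

The set $S(Y)$ is again covered by $P$ balls of radius $\rho$, so we can repeat the construction. Let $T$ be the composition of $l=\lceil C\sqrt P\log(1/\eta)\rceil$ such maps. On $Y$ we have $\|\bigwedge^2DT\|\le c\eta^2$, so $DT$ is within $\eta$ of an operator of rank at most one. Finally, $\Lip(DT)\le Cl/\rho$, and points move by at most $Cl\rho\le\eta$ because $s<2$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $Y$ be a small subset of the Euclidean space $\R^\nu$, and let $\beta\in(n,n+1)$, $\eta\in(0,1/2)$ and $\gamma>0$. There is a $1$-Lipschitz $T:\R^\nu\to\R^\nu$ with $\|T-\id\|_\infty\le\eta$ such that $T(Y)$ is covered by $(\nu/\eta)^C(1+\gamma^{-\beta})$ balls of radius $\gamma$. Here $C$ may also depend on $\beta$.
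\end{lemma}

\begin{proof}
The map of Lemma~\ref{lem:collapse} sends each of the given balls into a union of $C\kappa^{-n}$ balls of radius $2\kappa\rho$. Fix $\kappa<1/4$ with $C\kappa^{-n}\le(2\kappa)^{-\beta}$. Start from a cover of $Y$ by $P\le C\rho^{-s}$ balls of radius $\rho$, and iterate until the radius is at most $\gamma$. After $j$ steps we have $(2\kappa)^{-\beta j}P$ balls of radius $(2\kappa)^j\rho$. The total displacement is at most
$$
C\nu^C\rho^{1-\frac s{n+1}}\sum_{j\ge0}(2\kappa)^{j\left(1-\frac\beta{n+1}\right)},
$$
which is at most $\eta$ if $\rho$ is a sufficiently high power of $\eta/\nu$.
\end{proof}

\section{Flattening a Lipschitz map}

Say that $F:X\to\R^N$ is \emph{$(l,w,R)$-flat} if for every $x\in X$ there is a subspace $V$ of dimension at most $l$ such that $P_{V^\perp}F$ is $w$-Lipschitz on $B(x,R)$.

\begin{proposition}\label{prop:flat}
Let $F:X\to\R^N$ be $M$-Lipschitz, $\delta\in(0,1/2)$ and $\Gamma\ge2$. There is $G:X\to\R^N$ with the following properties.
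\begin{enumerate}
\item[(a)] $\|G-F\|_\infty\le C\delta M$.
\item[(b)] $G$ is $(n,C\delta M,\delta^C)$-flat.
\item[(c)] If $F$ is $(l,w,R+C)$-flat, then $G$ is $(l,\Gamma^C(w+\delta M),R)$-flat.
\item[(d)] For every pair, $|\Delta G|^2+c|\Delta G-\Delta F|^2\le|\Delta F|^2+C(\Gamma^{-2}+\delta)M^2d^2$.
\end{enumerate}
If $n=1$ and $F$ is $(1,w,C)$-flat, there is also a map $G$ that satisfies (a)--(c) with $\Gamma=2$, and
\begin{enumerate}
\item[(d$'$)] $\Lip(G)^2\le M^2+C(\delta M^2+w^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a colored $1$-net and $1$-Lipschitz functions $\chi_z:X\to[0,1]$, indexed by its points, that equal $1$ on $B(z,1)$ and vanish off $B(z,2)$. Put $\eta=\delta^{h+1}$. We define maps $F=F_0,\dots,F_h=G$, each of which will be $CM$-Lipschitz.

Given $F_{i-1}$ and $z$ of color $i$, let $E_z$ be the Minkowski sum of the Euclidean ball of radius $\delta M$ and the convex hull of $0$ and the quotients $\Delta F_{i-1}/d$ over pairs in $B(z,3)$. We choose a norm $\|\cdot\|_z$ whose unit ball $K_z$ satisfies
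\begin{equation}\label{eq:body}
E_z\subseteq K_z\subseteq C\Gamma E_z\qquad\text{and}\qquad K_z\subseteq\{e:\ |e|\le CM\}.
\end{equation}
For the first assertion, let $|\cdot|_z$ be a Hilbertian norm whose unit ball lies between $E_z$ and $\sqrt NE_z$. Take $\|e\|_z^2$ proportional to $|e|^2+(M/\Gamma)^2|e|_z^2$, with $K_z$ the smallest such ellipsoid containing $E_z$. For the second assertion, let $e_1$ be a longest vector in $E_z$ and let $\Pi$ be the projection onto $e_1^\perp$. Take $K_z=[-1,1]e_1+Z$, where $Z$ is a symmetric parallelepiped with $\Pi E_z\subseteq Z\subseteq C\Pi E_z$. Then~\eqref{eq:body} holds because $\Pi E_z\subseteq2E_z$, and the norm is isometric to that of $\ell_\infty^N$.

In both cases $F_{i-1}$ is $1$-Lipschitz on $B(z,3)$ for $\|\cdot\|_z$, so $F_{i-1}(B(z,1))$ is small. Let $T_z$ be given by Lemma~\ref{lem:rank} for this set and this norm, and put
$$
F_i=F_{i-1}+\sum_{z\text{ of color }i}\chi_z\cdot(T_z\circ F_{i-1}-F_{i-1}).
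$$
The $z$th summand takes values in $\eta K_z$, which gives (a). If $x,y\in B(z,3)$, then
\begin{equation}\label{eq:increment}
\Delta F_i\in\Delta(S\circ F_{i-1})+\eta dK_z,\qquad\text{where }S=(1-\chi_z(x))\id+\chi_z(x)T_z,
\end{equation}
and $S$ is $1$-Lipschitz for $\|\cdot\|_z$. Any other pair is either left unchanged or has $d\ge1$. For such a pair $|\Delta F_i-\Delta F_{i-1}|\le C\eta Md$. In particular $F_i$ is $CM$-Lipschitz.

To prove (c), suppose that $P_{V^\perp}F_{i-1}$ is $w$-Lipschitz on $B(x,R+5)$. If $B(z,2)$ meets $B(x,R)$, then~\eqref{eq:body} shows that $K_z$ is within $C\Gamma(w+\delta M)$ of $V$. Hence $P_{V^\perp}F_i$ is $C\Gamma(w+\delta M)$-Lipschitz on $B(x,R)$. Iterate this $h$ times.

To prove (b), fix $x$ and consider pairs in a ball about $x$ whose radius is a sufficiently high power of $\eta$. For each $i$, either $F_i=F_{i-1}$ on this ball, or the ball lies in $B(z,3)$ for some $z$ of color $i$. In the latter case~\eqref{eq:increment} and the bound on $\Lip(DT_z)$ give
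$$
\Delta F_i\in A_i\Delta F_{i-1}+C\eta dK_z,\qquad A_i=(1-\chi_z(x))\id+\chi_z(x)DT_z(F_{i-1}(x)).
$$
The operator $A_i$ is a contraction for $\|\cdot\|_z$, so its Euclidean norm is at most $C/\delta$. For some $i$ we have $x\in B(z,1)$, and then all of these increments $\Delta F_i$ are within $C\eta Md$ of a single subspace of dimension at most $n$. Each later color replaces the subspace by a linear image and multiplies the error by at most $C/\delta$. The final error is at most $C\delta Md$.

In the Hilbertian case $S$ is firmly nonexpansive for $\|\cdot\|_z$. Writing $e=\Delta F_{i-1}$ and $u=\Delta(S\circ F_{i-1})$, and using $|e|_z\le d$, we get $|u|^2+|e-u|^2\le|e|^2+(M/\Gamma)^2d^2$. Consequently every pair satisfies
$$
|\Delta F_i|^2+|\Delta F_i-\Delta F_{i-1}|^2\le|\Delta F_{i-1}|^2+C(\Gamma^{-2}+\eta)M^2d^2.
$$
Summing over $i$ and applying the Cauchy--Schwarz inequality proves (d).

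In the $\ell_\infty$ case, the proof of (c) shows that $E_z$ is within $w'=C(w+\delta M)$ of a line. For $e\in E_z$ we then have $|e\wedge e_1|\le2w'|e_1|$, that is, $|\Pi e|\le2w'$. So the squared radius of $K_z$ is at most $(\Lip(F_{i-1})+\delta M)^2+C(w')^2$, and (d$'$) follows from~\eqref{eq:increment}.
\end{proof}

\section{The random embedding}\label{sec:random}

Put $m=2n+1$ and fix $\beta\in(n,s]$ with $s+\beta<m$. In part (iii) we take $\beta=s$, which is allowed since $2s<3$. Fix $\theta\in(s/(m-\beta),1)$ and positive integers $q,k$ such that
\begin{equation}\label{eq:exponents}
\beta+q\left(\frac s\theta+\beta-m\right)<0\qquad\text{and}\qquad s\theta^k+2\beta-m<0.
\end{equation}
All of these choices depend only on $s$. Given parameters $\Lambda\ge2$ and $U>1$, set
$$
U_j=U^{\theta^j}\quad(1\le j\le k),\qquad U_{k+1}=U,\qquad A=\prod_{j=1}^{k+1}U_j,\qquad\mu=\frac1{7U}.
$$
A \emph{round} with top scale $t$ consists of $k+1$ \emph{stages}, with scales $\tau_1=\mu t$ and $\tau_{j+1}=\tau_j/U_j$. Note that $7\tau_{k+1}=t/A$, and that $\tau_{k+2}=\mu t/A$ is the first scale of the round with top scale $t/A$.

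\subsection{One round}
For each stage $j$, suppose that we are given a $\tau_j$-net $\mathcal V_j$ and \emph{bumps} $\lambda_{j,v}:X\to[0,2\tau_j]$ for $v\in\mathcal V_j$. These are $1$-Lipschitz functions that vanish off $B(v,2\tau_j)$ and are at least $\tau_j/\Lambda$ on $B(v,\tau_j)$. Call a map on a subset of $X$ \emph{thin at stage $j$} if every subset of its domain of diameter at most $\tau_j$ can be partitioned into at most $\Lambda U_j^\beta$ pieces, on each of which the map and every $\lambda_{j,v}$ oscillate by at most $\tau_{j+1}$.

Suppose also that for each $z$ in a $t$-net we are given an $m$-dimensional subspace $W_z\subseteq\R^N$. Write $P_z=P_{W_z}$ and $B_z=B(z,2t)$. A \emph{perturbation} at stage $j$ is a map
\begin{equation}\label{eq:perturbation}
\sum_z\ \sum_{v\in\mathcal V_j\cap B(z,3t)}\lambda_{j,v}\,\xi_{z,v},\qquad\xi_{z,v}\in W_z,\quad|\xi_{z,v}|\le c_0.
\end{equation}
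The constant $c_0$ is so small that this map and each inner sum are $1$-Lipschitz, have norm at most $\tau_j/4$, and oscillate by at most $\tau_{j+1}$ on each piece as above.

\begin{lemma}\label{lem:round}
There is a constant $C_1$ such that the following holds if $U\ge\Lambda^{C_1}$. Let $F:X\to\R^N$. Assume that $P_z(F+H')$ is thin on $B_z$ at stage $j$, for all $z$, all $j$, and every sum $H'$ of one perturbation from each earlier stage of the round. Then there is a sum $H$ of one perturbation from each stage such that $\|H\|_\infty\le\mu t$ and
$$
t/A\le d\le t\implies|\Delta(F+H)|\ge100\mu t/A.
$$
\end{lemma}

\begin{proof}
We may assume that all $U_j\ge1000$. Let $F_j$ be the map before stage $j$, so that $F_1=F$. We maintain the following property, with $Q_j=CU^{s\theta^{j-1}}$. For all $z$ and $x\in B_z$, the set
\begin{equation}\label{eq:crowd}
\{y\in B_z:\ |P_z(F_j(y)-F_j(x))|\le\tau_j\}
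\end{equation}
is covered by $Q_j$ sets of diameter at most $\tau_j$. For $j=1$ this follows from homogeneity.

Put $q_j=q$ for $j\le k$ and $q_{k+1}=1$. We will choose the perturbation at stage $j$ so that no $B_z$ contains points $x_0,\dots,x_{q_j}$, at mutual distances greater than $6\tau_j$, such that
\begin{equation}\label{eq:bad}
|P_z(F_{j+1}(x_a)-F_{j+1}(x_0))|\le100\tau_{j+1}\qquad\text{for all }a.
\end{equation}
For $j\le k$, this implies that each set~\eqref{eq:crowd} for $j+1$ is covered by $q$ balls of radius $6\tau_j$. It is then covered by $CU_j^s$ sets of diameter at most $\tau_{j+1}$, as required. For $j=k+1$ it gives the lemma, since every pair with $d\le t$ lies in some $B_z$.

Partition each $B_z$ by the Voronoi cells of a $\tau_j/2$-net, subdivide the cells using thinness, and choose a representative of each piece. Counting over all $z$, a set of diameter $8\tau_j$ contains at most $R=C\Lambda U_j^\beta$ representatives. Suppose that~\eqref{eq:bad} holds, and let $y_a$ represent $x_a$. Then
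\begin{equation}\label{eq:event}
|P_z(F_{j+1}(y_a)-F_{j+1}(y_0))|\le104\tau_{j+1}\qquad\text{for all }a.
\end{equation}
Moreover, the $y_a$ are at mutual distances greater than $4\tau_j$, and $|P_z(F_j(y_a)-F_j(y_0))|\le\tau_j$. Call a tuple of representatives in $B_z$ with these last two properties a \emph{candidate}. By the covering property of~\eqref{eq:crowd}, each representative belongs to at most $C(Q_jR)^{q_j}$ candidates.

Choose the $\xi_{z,v}$ independently and uniformly in the balls of radius $c_0$ in $W_z$. For a candidate and $a\ge1$, take $v_a\in\mathcal V_j$ within $\tau_j$ of $y_a$. The bump at $v_a$ vanishes at the other points of the candidate. Condition on all the vectors except $\xi_{z,v_1},\dots,\xi_{z,v_{q_j}}$. Then $P_zF_{j+1}(y_0)$ is fixed, while the other $P_zF_{j+1}(y_a)$ are independent and uniform in balls of $W_z$ of radius at least $c_0\tau_j/\Lambda$. So~\eqref{eq:event} has probability at most $p=(C\Lambda/U_j)^{mq_j}$.

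Two such events involve a common vector only if their candidates have points within $4\tau_j$ of each other. Each event is therefore independent of the collection of all but $d_*\le CR(Q_jR)^{q_j}$ others. By the Lov\'asz Local Lemma~\cite{EL75}, all of them can be avoided if $ep(d_*+1)\le1$. It suffices that
$$
\Lambda^CU_j^\beta\big(Q_jU_j^{\beta-m}\big)^{q_j}\le1.
$$
By~\eqref{eq:exponents} the left side is at most $\Lambda^CU^{-c}$, so this holds for large $C_1$.
\end{proof}

\subsection{Thin bumps}
Homogeneity alone gives thinness with the exponent $s$. To obtain the smaller exponent $\beta$, we prepare the bumps of all the stages in advance.

\begin{lemma}\label{lem:bumps}
Let $J\ge2$ be an integer, and let $(\tau_i)$ be a finite sequence of scales with $\tau_{i+1}\le\tau_i/2$. There are bumps $\lambda_{i,v}$, with parameter $\Lambda=J^C$, that have the following property. Every set of diameter at most $\tau_i$ can be partitioned into at most $\Lambda(\tau_i/\tau_{i+1})^\beta$ pieces, on each of which every $\lambda_{j,v}$ with $i-J\le j\le i$ oscillates by at most $\tau_{i+1}/J^2$.
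\end{lemma}

\begin{proof}
Take colored $\tau_i$-nets $\mathcal V_i$. For each color $a$, let $g_{i,a}$ initially be the distance to the points of $\mathcal V_i$ of color $a$, truncated at $3\tau_i$. We will change $g_{i,a}$ by at most $\tau_i/4$ in total. Let $\chi_i:\R\to[0,1]$ equal $1$ below $4\tau_i/3$, equal $0$ above $5\tau_i/3$, and be affine in between. At all times, $\chi_i(g_{i,a})$ then equals $1$ on the balls $B(v,\tau_i)$ of color $a$, and it vanishes off the union of the balls $B(v,2\tau_i)$ of color $a$.

At step $i$ we work with the map $\Psi:X\to\R^\nu$, $\nu\le h(J+1)$, whose coordinates are $(1-1/J)^{i-j}g_{j,a}$ for $i-J\le j\le i$. These weights are at least $1/4$. Changing $\Psi$ means changing the corresponding functions $g_{j,a}$. We will keep $\Lip(\Psi)\le2hJ$. Put $\eta=c/J$. For each color $a$ in turn and each $v\in\mathcal V_i$ of color $a$, Lemma~\ref{lem:cover} gives, after rescaling, a $1$-Lipschitz map $T_v$ such that $\|T_v-\id\|_\infty\le\eta\tau_i$ and $T_v\Psi(B(v,\tau_i))$ is covered by $J^C(\tau_i/\tau_{i+1})^\beta$ balls of radius $\tau_{i+1}$. On $B(v,2\tau_i)$, replace $\Psi$ by $\Theta_v\circ\Psi$, where
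$$
\Theta_v(y)=y+\chi_i(y_{i,a})(T_vy-y).
$$
The map $\Theta_v$ is $(1+3\eta)$-Lipschitz. The formula $\Theta_v\circ\Psi$ also gives the new map at points outside all the balls of color $a$, and distinct such balls are at distance at least $6\tau_i$. So for small $c$ each color increases $\Lip(\Psi)$ by at most $1$. Passing to step $i+1$ multiplies the old coordinates by $1-1/J$, deletes some of them, and adds $h$ new $1$-Lipschitz coordinates. Since $(1-1/J)2hJ+2h=2hJ$, the bound on $\Lip(\Psi)$ persists.

Step $i$ moves each $g_{j,a}$ by at most $4h\eta\tau_i$. This verifies the promised bound on the total change. It also shows that all the steps after $i$ together move each function by at most $\tau_{i+1}$.

Fix $v'\in\mathcal V_i$. On $B(v',\tau_i)$, each color acts by composition with a single $2$-Lipschitz map. Thus, at the end of step $i$, the set $\Psi(B(v',\tau_i))$ is covered by $J^C(\tau_i/\tau_{i+1})^\beta$ balls of radius $C\tau_{i+1}$. Consequently, any set of diameter at most $\tau_i$ splits into $J^C(\tau_i/\tau_{i+1})^\beta$ pieces on which the final functions $g_{j,a}$ with $i-J\le j\le i$ oscillate by at most $C\tau_{i+1}$. These final functions are $CJ$-Lipschitz. For $v\in\mathcal V_j$ of color $a$, define
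$$
\lambda_{j,v}=cJ^{-3}\tau_j\,\chi_j(g_{j,a})\,\mathbf 1_{B(v,2\tau_j)}.
$$
A piece meets at most one of the balls $B(v,2\tau_j)$ of each color, so these bumps have the required properties if $c$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We group the rounds into \emph{windows} of $L$ rounds each. Put
$$
D=A^L,\qquad r_b=D^{-b}\diam X,\qquad\omega_b=r_b^{-\e}.
$$
Window $b\ge0$ consists of the rounds with top scales $r_b,r_b/A,\dots,r_b/A^{L-1}$. In each part of the theorem we will specify $L,\Lambda$ and a number $M\ge1$, and take $U=\Lambda^{C_1}$. We will have $D^\e\le2$ for small $\e$.

Starting from $F_0=0$, we set $F_{b+1}=F_b'+\omega_bH_b$. Here $F'_b$ is a modification of $F_b$, and $H_b$ is the sum of the maps obtained by applying Lemma~\ref{lem:round} in the $L$ successive rounds, starting with $F_b'/\omega_b$. Thus $\|H_b\|_\infty\le2\mu r_b$ and $\Lip(H_b)\le CL$. We will arrange that
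\begin{equation}\label{eq:goal}
\|F_b'-F_b\|_\infty\le\mu r_b^{1-\e}\qquad\text{and}\qquad\Lip(F_b)\le M\omega_b.
\end{equation}
Stop when $r_b$ is less than the least distance in $X$, and call the resulting map $F$.

Let us first check that this suffices. Suppose that $r_{b+1}<d\le r_b$, so that $\omega_b\le d^{-\e}\le2\omega_b$. Consider the round with $t/A<d\le t$. Immediately after it, the images of the pair are at distance at least $100\mu\omega_bt/A$. The remaining rounds of the window move each image by at most $2\mu\omega_bt/A$. The later windows move it by at most
$$
3\mu\sum_{b'>b}r_{b'}^{1-\e}\le12\mu\omega_br_{b+1}\le12\mu\omega_bt/A.
$$
Together with~\eqref{eq:goal}, this gives
\begin{equation}\label{eq:distortion}
\frac\mu Ad^{1-\e}\le|\Delta F|\le CMd^{1-\e}.
\end{equation}
The distortion is therefore at most $M\Lambda^C$.

\subsubsection*{Part (i)}
Take $L=1$, $F_b'=F_b$ and $W_z=\R^{2n+1}$. Use the bumps of Lemma~\ref{lem:bumps} with $J=\lceil\e^{-2}\rceil$, so that $\Lambda$, $U$ and $A$ are at most $\e^{-C}$. Since $\Lip(F_b)\le C\sum_{b'<b}\omega_{b'}$, the estimate~\eqref{eq:goal} holds with $M=C/\e$.

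It remains to check thinness at a stage $i$ of window $b$, where stages are now numbered consecutively. Divide the current map by $\omega_b$. On a piece from Lemma~\ref{lem:bumps}, the last $J$ stages contribute at most $CJ$ nonzero terms with bounded coefficients. Their total oscillation is at most $C\tau_{i+1}/J\le\tau_{i+1}/2$. The sum of the older stages has Lipschitz constant at most $C\e^{-1}A^{-c\e J}\le e^{-c/\e}$, so it oscillates by at most $e^{-c/\e}U\tau_{i+1}\le\tau_{i+1}/2$. Part (i) now follows from~\eqref{eq:distortion}.

\subsubsection*{Parts (ii) and (iii)}
Put
$$
\delta=\e^{C_2},\qquad L=\lceil C_3\log(1/\e)\rceil,\qquad M=L/\sqrt\e.
$$
We choose $C_2$ large, then $C_3$ large, and then $\e$ small. In part (ii), use the bumps of Lemma~\ref{lem:bumps} with $J=(N+1)(k+1)L$. In part (iii), use $\lambda_{i,v}=\max\{0,2\tau_i-d(\cdot,v)\}$ and $\Lambda=CL^s$. In both cases $\Lambda$, $U$ and $A$ are at most $L^C$, so $D^\e\le2$ and the distortion bound is $\e^{-1/2}L^C$.

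Along with~\eqref{eq:goal}, we maintain a decomposition $F_b=G_b+S_b$, with $G_0=S_0=0$, that has two properties.
\begin{itemize}
\item $G_b$ is $(n,\delta\omega_b/\e,3r_b/\e)$-flat.
\item Each coordinate of $S_b$ is the corresponding coordinate of $\sum_{b_0\le b'<b}\omega_{b'}H_{b'}$ for some $b_0\ge b-N$, which may depend on the coordinate.
\end{itemize}
For the inductive step, rescale the metric and the maps so that $r_b=\omega_b=1$. Then $\Lip(S_b)\le CL$.

In part (ii), transfer the $j$th coordinate of $S_b$ to $G_b$, where $j\equiv b\pmod N$. This gives a decomposition $F_b=G^++S^-$ in which $G^+$ is $2M$-Lipschitz and $(n+1,\delta/\e,3/\e)$-flat. Let $G_{b+1}$ be the result of applying Proposition~\ref{prop:flat} to $G^+$ with $\Gamma=1/\e$, and put $F_b'=G_{b+1}+S^-$. For every pair,
$$
|\Delta F'_b|^2-|\Delta F_b|^2=|\Delta G_{b+1}|^2-|\Delta G^+|^2+2\langle\Delta G_{b+1}-\Delta G^+,\Delta S^-\rangle.
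$$
The last term is at most $c|\Delta G_{b+1}-\Delta G^+|^2+CL^2d^2$, where $c$ is the constant in (d). Hence
\begin{equation}\label{eq:prepared}
\Lip(F'_b)^2\le M^2+CL^2.
\end{equation}
By (c), the map $G_{b+1}$ is $(n+1,\e,2/\e)$-flat if $C_2$ is large. Since $N-(n+1)=m$, for each $z\in X$ we can choose an $m$-dimensional subspace $W_z$ such that $P_zG_{b+1}$ is $\e$-Lipschitz on $B(z,2/\e)$. In particular,
\begin{equation}\label{eq:normal}
P_zF'_b\text{ is $CL$-Lipschitz on }B(z,2/\e).
\end{equation}
At each stage $i$ of the window, the current map is $G_{b+1}$ plus a combination, with bounded coefficients, of bumps from the last $J$ stages. On a piece from Lemma~\ref{lem:bumps} inside $B_z$, this combination oscillates by at most $C\tau_{i+1}/J$, while $P_zG_{b+1}$ oscillates by at most $\e U\tau_{i+1}$. So the thinness hypothesis of Lemma~\ref{lem:round} holds.

In part (iii), the whole map $F_b$ is $(1,CL,3/\e)$-flat. Let $G_{b+1}=F'_b$ be the result of applying the second assertion of Proposition~\ref{prop:flat} to $F_b$, and put $S^-=0$. Then (d$'$) gives~\eqref{eq:prepared}. By (c), the map $F_b'$ is $(1,CL,2/\e)$-flat, so~\eqref{eq:normal} holds for suitable $3$-dimensional subspaces $W_z\subseteq\R^4$. Throughout the window, the projection of the current map onto $W_z$ is $CL$-Lipschitz on $B_z$. Partitioning into sets of diameter at most $\tau_{i+1}/(CL)$ shows that it is thin, since $\beta=s$.

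In both parts we thus obtain $H_b$, and we put $S_{b+1}=S^-+H_b$. This has the required form, because each coordinate is erased at least once in every $N$ windows. By (a), $\|F_b'-F_b\|_\infty\le C\delta M\le\mu$. By (b), the map $G_{b+1}$ is $(n,\delta/\e,\delta^C)$-flat, and $\delta^C\ge3/(\e D)$ if $C_3$ is large. This is the required flatness.

It remains to bound $\Lip(F_{b+1})$. Suppose first that $d\le1/\e$. At each stage, only boundedly many of the inner sums in~\eqref{eq:perturbation} have a nonzero increment on the pair. For each such $z$, the increment lies in $W_z$ and both points lie in $B(z,2/\e)$. Hence~\eqref{eq:normal} gives
$$
|\langle\Delta F'_b,\Delta H_b\rangle|\le CL^2d^2.
$$
If $d>1/\e$, the same bound follows from $|\Delta F'_b|\le2Md$ and $|\Delta H_b|\le1$. Consequently,
$$
\Lip(F_{b+1})^2\le M^2+CL^2\le M^2+L^3=M^2(1+\e L)\le M^2D^{2\e}.
$$
This is~\eqref{eq:goal} for $b+1$, and the proof is complete.\qed

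\section{The lower bound}\label{sec:lower}

In this section constants depend only on $n$ and $\sigma$. Let $\Sigma$ be the $n$-skeleton of a regular $(2n+2)$-simplex of diameter $1$ in a Euclidean space $E$. The van Kampen--Flores theorem~\cite[Thm.~5.1.1]{Mat03} states that every continuous map $\Sigma\to\R^{2n}$ takes the same value at two points that lie in disjoint faces. Such points are at distance at least $c$.

Choose $2^{-k}$-nets $\mathcal N_k$ of $\Sigma$ for $k\ge0$, with $\mathcal N_0=\{u_0\}$. For $k\ge1$, assign to each $u\in\mathcal N_k$ a parent $u'\in\mathcal N_{k-1}$ within distance $2^{1-k}$. In $\R\times E$, with the norm $\max\{|t|,|u|\}$, consider the set consisting of $\{0\}\times\Sigma$, the points $(\pm2^{1-k},u)$ for $u\in\mathcal N_k$, and the points $a=(-3,u_0)$ and $b=(3,u_0)$. Attach to this metric space an abstract segment of length $2^{1-k}$ from $(\pm2^{1-k},u)$ to $(\pm2^{2-k},u')$, and say that it has \emph{level} $k$. Attach also segments of length $1$ and level $0$ from $a$ to $(-2,u_0)$ and from $b$ to $(2,u_0)$. Whenever we attach a space, distances from it to the rest are measured by the shortest route through the two attaching points. Existing distances are unchanged.

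Divide each segment into $Q$ equal parts and retain only their endpoints. Pairs of consecutive points will be called \emph{edges}. Divide all distances by $6$, and call the resulting space $G$. We identify $\Sigma$ with its copy in $G$. We have $d(a,b)=1$. If $\ell_e$ is the length of the edge $e$, then
$$
\sum_e\ell_e^\sigma\le CQ^{1-\sigma}\sum_{k\ge0}2^{k(n-\sigma)},
$$
with $C$ independent of $Q$. Fix $Q$ so that this sum is at most $1/2$.

Attach to each edge $e$ a copy of $G$ scaled by $\ell_e$, gluing $a,b$ to the endpoints of $e$. Repeat with the edges of the new copies, and so on. The union is a bounded space $X=G\cup\bigcup_eX_e$, in which $X_e$ is a copy of $X$ scaled by $\ell_e$. The space in Theorem~\ref{thm:lower} is the completion of $X$.

\begin{lemma}\label{lem:dimension}
We have $\dim_AX\le\sigma$. In particular, the completion of $X$ is compact.
\end{lemma}

\begin{proof}
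If $e$ has level $k$, then $\ell_e\asymp2^{-k}$ and $X_e$ is within $C2^{-k}$ of $\Sigma$. A set of diameter $R$ meets at most $C(1+2^kR)^n$ of the copies of level $k$. Let $f(r)$ be the least number of sets of diameter at most $C'r$ that cover $X$, where $C'$ is a large constant. The copies with $\ell_e\le r$ lie within $Cr$ of $\Sigma$, so for $r<1$,
$$
f(r)\le Cr^{-n}+\sum_{e:\ \ell_e>r}f(r/\ell_e).
$$
Since $\sum_e\ell_e^\sigma\le1/2$, induction gives $f(r)\le2Cr^{-\sigma}$.

Now let $Y\subseteq X$ have diameter $R$, and let $0<r\le R$. We must cover $Y$ by $C(R/r)^\sigma$ sets of diameter at most $Cr$. Passing to a smallest copy of $X$ that contains $Y$ and rescaling, we may assume that $Y$ is contained in no $X_e$. Then every point of $Y\cap X_e$ is within $R$ of an endpoint of $e$.

The part of $Y$ in $\Sigma$ and in the copies with $\ell_e\le r$ needs $C(R/r)^n$ sets. The copies with $r<\ell_e\le R$ need at most
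$$
C\sum_{k:\ 2^{-k}\le CR}(2^kR)^n(2^{-k}/r)^\sigma\le C(R/r)^\sigma
$$
sets. Only boundedly many copies with $\ell_e>R$ meet $Y$. Indeed, their edges have endpoints within $3R$ of each other, and comparison of first coordinates shows that their levels differ by a bounded amount.

Finally, put $\lambda=1/(6Q)$. The point $a$ belongs to a single edge of $G$, whose length is $\lambda$. By induction, all points at distance less than $\lambda^j$ from $a$ belong to one copy of $X$ scaled by $\lambda^j$, and the same is true of $b$. Thus if $\ell_e>R$, then $Y\cap X_e$ lies in two copies scaled by at most $R/\lambda$. The bound on $f$ covers these by $C(R/r)^\sigma$ sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $X$ contains $\Sigma$, it has no topological embedding into $\R^{2n}$. Suppose that $F$ maps $X$ into a Hilbert space and that $d^{1-\e}\le|\Delta F|\le Dd^{1-\e}$. Let $M\le D$ be the supremum of $|\Delta F|/d^{1-\e}$ over the edges of all generations. Choose an edge on which this ratio is at least $(1-\e)M$. Restricting to the copy of $X$ attached to this edge and rescaling, we may assume that
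\begin{equation}\label{eq:stretched}
|F(a)-F(b)|\ge(1-\e)M.
\end{equation}
Every edge $e$ is still mapped to a pair at distance at most $M\ell_e^{1-\e}$.

By K\"onig's lemma, each $p\in\Sigma$ is the limit of a chain of edges of $G$ that starts at $a$ and has $Q$ edges of each level. The lengths of these edges sum to $1/2$. Since $\ell^{1-\e}-\ell\le\e\sqrt\ell\log(1/\ell)$ for $\ell\in(0,1)$ and $\e<1/2$, and since the lengths decay geometrically, their $(1-\e)$th powers sum to at most $1/2+C\e$. The same applies to $b$. Therefore
\begin{equation}\label{eq:lens}
\max\{|F(p)-F(a)|,|F(p)-F(b)|\}\le\left(\tfrac12+C\e\right)M\qquad\text{for all }p\in\Sigma.
\end{equation}
By~\eqref{eq:stretched}, \eqref{eq:lens} and the parallelogram identity, $F(\Sigma)$ is within $C\sqrt\e M$ of the midpoint of $F(a)$ and $F(b)$. As $\diam F(\Sigma)\ge c$, we get $D\ge M\ge c/\sqrt\e$.

Suppose now that the target is $\R^{2n+1}$, and let $u$ be the unit vector in the direction of $F(b)-F(a)$. By~\eqref{eq:stretched} and~\eqref{eq:lens},
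$$
\left(\tfrac12-C\e\right)M\le\langle F(p)-F(a),u\rangle\le\left(\tfrac12+C\e\right)M\qquad\text{for all }p\in\Sigma.
$$
Apply the van Kampen--Flores theorem to the projection of $F|_\Sigma$ onto $u^\perp\cong\R^{2n}$. We obtain $p,p'\in\Sigma$ with $d(p,p')\ge c$ such that $F(p)-F(p')$ is parallel to $u$. Hence
$$
c\le|F(p)-F(p')|=|\langle F(p)-F(p'),u\rangle|\le C\e M,
$$
and so $D\ge M\ge c/\e$.
\end{proof}

\end{document}
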